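\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\OP}{O_{\bP}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Critical power-law random matrices]{Fractal eigenvectors and singular continuous spectrum for critical power-law random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the $n\times n$ symmetric random matrix whose $(x,y)$ entry is Gaussian with standard deviation of order $(1+|x-y|)^{-1}$, perturbed on the diagonal by independent Cauchy variables of arbitrarily small scale. It is the spatial counterpart of heavy-tailed matrices with index $\alpha=1$, and it is predicted to be critical for the Anderson transition at every value of the coupling. We prove that its eigenvectors are neither localized nor extended: their mean entropy lies between $c\log n$ and $(1-c)\log n$. The corresponding operator on $\bZ$ has almost surely purely singular continuous spectrum. In every dimension $d$, we prove that with amplitudes of order $|x-y|^{-d}$ the operator has no eigenvalue, however strong the disorder.
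\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma$ be an even, positive and square summable function on $\bZ^d$. We take centered Gaussian variables $(T_{xy})_{x,y\in\bZ^d}$ with variances $\sigma(x-y)^2$, independent up to the symmetry $T_{xy}=T_{yx}$, and an independent family $(\xi_x)_{x\in\bZ^d}$ of i.i.d.\ standard Cauchy variables. For $\gamma>0$, we set
\begin{equation}\label{eq:model}
H=T+\gamma\,\diag(\xi).
\end{equation}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors of $\ell^2(\bZ^d)$ (Appendix \ref{app:sa}). Its restriction to $\Lambda\subset\bZ^d$ is denoted by $H_\Lambda$, and $H_n$ is the restriction to $\{1,\dots,n\}^d$.

Suppose that $\sigma(x)$ is of order $|x|^{-d/\alpha}$ with $0<\alpha<2$. If $x$ and $y$ are drawn uniformly in a large cube of $N$ sites, the limit law of $N^{1/\alpha}H_{xy}$ has a tail of order $t^{-\alpha}$. Filling a matrix with independent copies of such a variable, and thus forgetting the geometry, gives the heavy-tailed matrices of Cizeau and Bouchaud \cite{CB}. Power-law interactions are one of the standard motivations for that ensemble, see \cite{TBT}.

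Cizeau and Bouchaud predicted localized eigenvectors, extended eigenvectors, and an intermediate phase between the two. Bordenave and Guionnet \cite{BG13} proved delocalization for $1<\alpha<2$, and a form of localization at large energy for $\alpha<2/3$. The delocalization results were extended in \cite{BG17,ALY}, and a mobility edge was identified in \cite{ABL} for $\alpha$ close to $0$ or slightly below $1$. The current picture \cite{TBT} is that the mean-field ensemble has no intermediate phase, and that localized states exist exactly when $\alpha<1$.

In the spatial model the threshold $\alpha=1$ is the decay $|x|^{-d}$, which for $d=3$ is that of dipolar forces. It is the borderline left out by Anderson's original argument for localization \cite{And}. Levitov \cite{Lev} argued that at this decay resonances occur at all scales and destroy localization at any disorder. For $d=1$, Mirlin, Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS} introduced the power-law random band matrix, which is \eqref{eq:model} with $\gamma=0$ and $\sigma(x)^2$ of order $(1+x^2/b^2)^{-1}$. They predicted that it is critical for \emph{every} $b>0$, with eigenvectors spread over fractal sets. This ensemble has become a standard model for the critical point of an Anderson transition, see \cite{ME,EM}.

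Rigorous results have concerned the two sides of this critical line. Aizenman and Molchanov \cite{AM} proved localization at large disorder for hopping terms decaying with an exponent larger than $d$. Von Soosten and Warzel \cite{vSW} studied a hierarchical analogue away from its critical parameter. Fan, Yang and Yin \cite{FYY} obtained lower bounds on localization lengths for power-law band matrices of large width. We are not aware of a result that determines the nature of the spectrum at the critical decay with fixed $b$.

In this paper we prove that \eqref{eq:model} is critical for all $b>0$ and all $\gamma>0$. Thus an intermediate phase does exist at $\alpha=1$ once the geometry is restored.

\subsection{Main results}

We write $|x|$ for the supremum norm and consider the two conditions
\begin{align}
\sigma(x)&\le \sigma_+(1+|x|)^{-d},\label{eq:upper}\\
\sigma(x)&\ge \sigma_-(1+|x|)^{-d},\label{eq:lower}
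\end{align}
for some constants $\sigma_\pm>0$ and all $x\in\bZ^d$. No assumption is made on the sizes of $\sigma_\pm$ and $\gamma$. Unless stated otherwise, constants depend only on $d$, $\sigma$ and $\gamma$.

Let $(v_k)$ be an orthonormal basis of eigenvectors of $H_n$. The mean proportion of their mass that is carried by coordinates of squared amplitude at most $t$ is
$$
m_n(t)=\frac1{n^d}\,\bE\sum_k\sum_x v_k(x)^2\,\ind\big(v_k(x)^2\le t\big).
$$
For localized eigenvectors this proportion is small as soon as $t$ is small. For extended eigenvectors it is close to $1$ as soon as $t\gg n^{-d}$. We also introduce the entropy $S(v)=-\sum_xv(x)^2\log v(x)^2$, which ranges from $0$ for a coordinate vector to $d\log n$ for a flat vector.

\begin{theorem}[Fractal eigenvectors]\label{th:vect}
Let $d=1$ and assume \eqref{eq:upper} and \eqref{eq:lower}.
\begin{enumerate}
\item[(i)] There exist $c,C>0$ such that $m_n(n^{-1+c})\le Cn^{-c}$ for all $n\ge1$.
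\item[(ii)] For every $\e>0$ there exists $c_\e>0$ such that $m_n(n^{-c_\e})\ge1-\e$ for all large $n$.
\end{enumerate}
Consequently, for some $c>0$ and all large $n$,
\begin{equation}\label{eq:entropy}
c\log n\le\frac1n\,\bE\sum_{k=1}^nS(v_k)\le(1-c)\log n.
\end{equation}
\end{theorem}

By (i), all but $o(n)$ eigenvectors have almost all their mass on at most $n^{1-c}$ coordinates. By (ii), all but $o(n)$ of them satisfy $\|v\|_4=o(1)$, and most of the mass is spread over polynomially many coordinates. In the language of \cite{EM}, \eqref{eq:entropy} says that the information dimension $D_1$ is strictly between $0$ and $1$.

The same phenomenon takes place in the energy variable. Let $\mu_x$ be the spectral measure of $H$ at the coordinate vector $e_x$.

\begin{theorem}[Singular continuous spectrum]\label{th:spec}
Let $d=1$ and assume \eqref{eq:upper} and \eqref{eq:lower}. There exists $c>0$ such that almost surely, for all $x\in\bZ$ and $\mu_x$-almost every $\lambda$,
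\begin{equation}\label{eq:locdim}
0<\limsup_{\eta\downarrow0}\frac{\log\mu_x([\lambda-\eta,\lambda+\eta])}{\log\eta}\le1-c.
\end{equation}
In particular the spectrum of $H$ is purely singular continuous, and the spectral measures are carried by a set of Hausdorff dimension at most $1-c$.
\end{theorem}

Theorem \ref{th:vect}(i) and the upper bound in \eqref{eq:locdim} use only \eqref{eq:upper}. The other half of both theorems uses only \eqref{eq:lower} and holds in every dimension. This confirms Levitov's prediction for the model \eqref{eq:model}.

\begin{theorem}[Absence of localization]\label{th:noloc}
Let $d\ge1$ and assume \eqref{eq:lower}. Then Theorem \ref{th:vect}(ii) and the lower bound in \eqref{eq:locdim} hold. In particular, almost surely $H$ has no eigenvalue.
\end{theorem}

The results have the following limitations. The Cauchy term may be arbitrarily small, but our proofs do not cover $\gamma=0$. The exponents we obtain are not sharp, and we do not determine the multifractal spectrum or the eigenvalue statistics. The exponent in Theorem \ref{th:vect}(ii) depends on $\e$, so we do not get a polynomial upper bound on $\bE\|v\|_4^4$.

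The proof of Theorem \ref{th:vect}(i) rests on the decay of a fractional moment of the imaginary part of the resolvent, which is the criterion used in \cite{BG13}. There the decay came from a contraction at large energy. Here there is no small parameter. We use Lloyd's observation \cite{Llo} that averaging over a Cauchy potential amounts to making it imaginary, and hence absorbing. We start with absorption at all sites and convert it back into disorder behind an expanding front. The imaginary part of the resolvent is then a positive martingale, and we show that it has fluctuations of relative size one at every scale. The principle that a positive martingale decays when the sum of the squared local weights diverges is familiar from directed polymers \cite{CH,CSY}. The divergence we find is logarithmic, as in the Mermin--Wagner argument for the sigma model of \cite{MFDQS}. The other classical marginal case, the planar Anderson model, is treated in the recent preprint \cite{OAI}, which we do not use.

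The proof of Theorem \ref{th:noloc} implements Levitov's resonance mechanism; on trees, a rigorous theory of such resonances is due to Aizenman and Warzel \cite{AW}. In a box of $N$ sites, $T$ contains a matrix from the Gaussian Orthogonal Ensemble (GOE) with entries of size $1/N$, a structure which is also the basis of \cite{vSW}. The box also contains a state whose energy is within $O(1/N)$ of any given energy. We show that the GOE transfers to this state a fixed proportion of the mass of the Green function.

The paper has three further sections. Section \ref{sec:upper} bounds the fractional moment of the resolvent from above. Section \ref{sec:lower} bounds the imaginary part of the self-energy from below. Section \ref{sec:proofs} deduces the three theorems. The identities for Cauchy variables are gathered in Appendix \ref{app:cauchy}, and self-adjointness is checked in Appendix \ref{app:sa}.

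Dividing $H$ by $\gamma$, we assume from now on that $\gamma=1$. The resolvent of $H_\Lambda$ is $R(z)=(H_\Lambda-z)^{-1}$, where $z=E+i\eta$ and $\eta>0$. We write $\ind_A$ for the coordinate projection on a set $A$, and $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm.

\section{Upper bound on a fractional moment of the resolvent}\label{sec:upper}

In this section $d=1$.

\begin{theorem}[Decay of the fractional moment]\label{th:frac}
Assume \eqref{eq:upper}. There exist $c,C>0$ such that for every finite $\Lambda\subset\bZ$, $x\in\Lambda$, $E\in\bR$ and $0<\eta\le1$,
$$
\bE\big(\Im R(z)_{xx}\big)^{1/4}\le C\eta^c.
$$
\end{theorem}

We first give the proof, assuming two lemmas which are established in Section \ref{sec:tech}. By translation invariance we take $x=0$. The expectation over $\xi$, with $T$ fixed, is denoted by $\bE_\xi$.

\subsection{Partial absorption}

For $a\in[0,1]^\Lambda$, let
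$$
G=G^a=\Big(T_\Lambda+\diag\big((1-a_x)\xi_x-ia_x\big)-z\Big)^{-1}.
$$
Thus $G=R(z)$ when $a\equiv0$, and $G$ does not depend on $\xi$ when $a\equiv1$. The matrix $G$ is complex symmetric and satisfies the Ward identity
\begin{equation}\label{eq:ward}
g_x:=\Im G_{xx}=\sum_{y}(\eta+a_y)|G_{xy}|^2.
\end{equation}
Keeping only the term $y=x$ gives $g_x\le(\eta+a_x)^{-1}$. We set $\zeta_x=G_{0x}^2/g_0$, so that
\begin{equation}\label{eq:shares}
\sum_x(\eta+a_x)|\zeta_x|=1.
\end{equation}
Given $M\ge1$ and weights $\omega\in[0,\infty)^\Lambda$, we define
$$
Y=M+\sum_x\omega_xg_x,\qquad \Phi=g_0^{1/4}\,Y^{1/2}.
$$
The factor $Y$ will serve to discard the configurations in which many $g_x$ are large. The first lemma quantifies the decrease of $\bE_\xi\Phi$ when absorption is traded for disorder.

\begin{lemma}[Effect of one site]\label{le:site}
The function $(a,\omega)\mapsto\bE_\xi\Phi$ is $C^1$, and
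$$
\frac{\partial}{\partial a_x}\bE_\xi\Phi\ \ge\ \frac1{16}\,\bE_\xi\left[\Phi\,\frac{|\zeta_x|^2}{2g_x+|\zeta_x|}\right].
$$
In particular, taking $\omega=0$, $\bE_\xi\,g_0^{1/4}$ is nondecreasing in each $a_x$.
\end{lemma}

We now choose a path of profiles $a$. For $L\ge1$, let $u_x=L-|x|$, and define
$$
I=\{x\in\Lambda:u_x>L^{1/3}\},\qquad O=\Lambda\setminus I,\qquad
a_x(L)=\begin{cases}L^{1/2}u_x^{-3/2}&\text{if }x\in I,\\ 1&\text{if }x\in O.\end{cases}
$$
Each $a_x(L)$ is continuous and nonincreasing in $L$, and $a(1)\equiv1$. For $L>1$ we have $0\in I$. Denoting by a dot the derivative in $L$, we have for $x\in I$
\begin{equation}\label{eq:profile}
a_x\ge\frac1L,\qquad -\dot a_x=a_x\Big(\frac3{2u_x}-\frac1{2L}\Big)\ge\frac{a_x}{u_x}.
\end{equation}
The coupling across the front is measured by the operator norm
$$
\Theta(L)=\big\|\big(T_{yx}\,a_x(L)^{-1/2}\big)_{y\in O,\,x\in I}\big\|.
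$$
The next lemma is the only place in this section where the decay of $\sigma$ is used.

\begin{lemma}[Coupling across the front]\label{le:front}
There exists $C_1\ge1$, independent of $\Lambda$, such that for all $\ell\ge0$ and $0\le\theta\le1$,
$$
\bE\exp\Big(\theta\int_1^{e^\ell}\Theta(L)\frac{dL}L\Big)\le e^{C_1\theta\ell}.
$$
\end{lemma}

\subsection{Proof of Theorem \ref{th:frac}}

Throughout, $1<L\le1/\eta$ and $a=a(L)$.

\subsubsection*{Step one: part of the absorption takes place in $I$}
Let $\psi=Ge_0$. Since $0\notin O$, the equation for $\psi$ restricted to $O$ is
$$
(T_O-z-i)\psi_O=-T_{O,I}\psi_I.
$$
Hence
$$
(1+\eta)\|\psi_O\|^2\le\|T_{O,I}\psi_I\|^2\le\Theta^2\sum_{x\in I}a_x|\psi_x|^2.
$$
On $I$ we have $\eta\le1/L\le a_x$. Therefore \eqref{eq:shares} gives
\begin{equation}\label{eq:inside}
\frac1{2+\Theta^2}\le\sum_{x\in I}a_x|\zeta_x|\le1.
\end{equation}

\subsubsection*{Step two: lower bound on the fluctuations}
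Set
$$
X=\sum_{x\in\Lambda,\ |x|<L}(Lu_x)^{-1/2}g_x.
$$
For $x\in I$ we have $a_xu_x=L(Lu_x)^{-1/2}$ and $u_x\le L$. By \eqref{eq:inside},
$$
\sum_{x\in I}a_xu_x\big(2g_x+|\zeta_x|\big)\le L(2X+1).
$$
We apply the Cauchy--Schwarz inequality to $\sum_{x\in I}a_x|\zeta_x|$ and use \eqref{eq:profile} and \eqref{eq:inside}. This yields
\begin{equation}\label{eq:rate}
\sum_x|\dot a_x|\,\frac{|\zeta_x|^2}{2g_x+|\zeta_x|}\ \ge\ \frac1{L\,(2+\Theta^2)^2(2X+1)}.
\end{equation}

\subsubsection*{Step three: choice of the weights}
We take
$$
\omega_x(L)=\begin{cases}\big(L+\sqrt{Lu_x}\big)^{-1}&\text{if }|x|\le L,\\ L/x^2&\text{if }|x|>L.\end{cases}
$$
These functions are absolutely continuous in $L$. A direct computation gives $\dot\omega_x=-(2L)^{-1}(Lu_x)^{-1/2}$ for $|x|<L$, and $\dot\omega_x=x^{-2}$ for $|x|>L$. In the second case $g_x\le1$, and $\sum_{|x|>L}x^{-2}\le4/L$. Thus, for $L$ not an integer,
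\begin{equation}\label{eq:weights}
L\sum_x\dot\omega_xg_x\le4-\frac X2,\qquad M\le Y\le M+4+X.
\end{equation}

\subsubsection*{Step four: the differential inequality}
Let $F(L)=\bE_\xi\Phi$, evaluated at $(a(L),\omega(L))$. By Lemma \ref{le:site}, \eqref{eq:rate} and \eqref{eq:weights}, for almost every $L$ we have $L\dot F\le\bE_\xi[\Phi\Delta]$, where
$$
\Delta=-\frac1{16(2+\Theta^2)^2(2X+1)}+\frac{4-X/2}{2Y}.
$$
Let $K=6C_1$ and $M=1584\,(2+K^2)^2$. If $X\ge16$, then
$$
\Delta\le-\frac X{8(M+4+X)}\le-\frac2{M+20}\le-\frac1M.
$$
If $X<16$, the second term of $\Delta$ is at most $2/M$. If moreover $\Theta\le K$, the first term is at most $-3/M$. In all cases,
$$
\Delta\le-\frac1M+\frac3M\,\ind(\Theta>K)\le-\frac1M+\frac{3\Theta}{KM}.
$$
The right side does not depend on $\xi$, and $F(1)\le C$. With $\ell=\log(1/\eta)$, we obtain
$$
F(1/\eta)\le C\exp\Big(-\frac\ell M+\frac3{KM}\int_1^{e^\ell}\Theta(L)\frac{dL}L\Big).
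$$
By the last assertion of Lemma \ref{le:site} and the bound $Y\ge1$, we have $\bE_\xi(\Im R(z)_{00})^{1/4}\le F(1/\eta)$. Taking the expectation over $T$ and using Lemma \ref{le:front},
$$
\bE\big(\Im R(z)_{00}\big)^{1/4}\le C\exp\Big(-\frac\ell M+\frac{3C_1\ell}{KM}\Big)=C\eta^{1/(2M)}.
$$
This proves Theorem \ref{th:frac}.\qed

\subsection{Proofs of the two lemmas}\label{sec:tech}

\begin{proof}[Proof of Lemma \ref{le:site}]
The first and second derivatives of $G_{00}$ with respect to the diagonal entries are $-G_{0x}^2$ and $2G_{0x}G_{xy}G_{y0}$. By \eqref{eq:ward}, they are bounded by $g_0/\eta$ and $2g_0/\eta^2$. Hence $\Phi$ has bounded derivatives up to order two, and Lemma \ref{le:deriv} applies.

Let $p=p(t)$ and $q=q(t)$ be the positive factors by which $g_0$ and $Y$ are multiplied when $G$ is replaced by $G+Ge_xe_x^{\top}G/(t-G_{xx})$. The integrand in Lemma \ref{le:deriv} is
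$$
\Phi\Big(p^{1/4}q^{1/2}-1-\frac{p-1}4-\frac{q-1}2\Big)\le-\frac\Phi4\,(\sqrt p-1)^2,
$$
where we used $p^{1/4}q^{1/2}\le(\sqrt p+q)/2$. Now $p-1=\Im\big(\zeta_x/(t-G_{xx})\big)$. Since $\int_\bR(t-G_{xx})^{-2}dt=0$ and $\int_\bR|t-G_{xx}|^{-2}dt=\pi/g_x$, we find
$$
\int_\bR(p-1)^2dt=\frac{\pi|\zeta_x|^2}{2g_x}.
$$
Moreover $(\sqrt p+1)^2\le2+2p\le4+2|\zeta_x|/g_x$. It follows that
$$
\int_\bR(\sqrt p-1)^2dt\ge\frac{\pi|\zeta_x|^2}{4(2g_x+|\zeta_x|)},
$$
which gives the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:front}]
Let $L'=\lceil L-L^{1/3}\rceil$. Set $r_x=L'-|x|$ for $x\in I$, and $r_y=|y|-L'+1$ for $y\in O$. These are positive integers with $r_x\le L$ and $|x-y|\ge\max(r_x,r_y)$. Since $u_x\le r_x+L^{1/3}$,
\begin{equation}\label{eq:ainv}
a_x^{-1}\le C\big(1+r_x^{3/2}L^{-1/2}\big)\le C'r_x.
\end{equation}

An $m\times m$ matrix with independent centered Gaussian entries of variances at most $s^2$ has expected norm at most $Cs\sqrt m$ \cite[Theorem 4.4.5]{Ver}. Fix $i\ge0$ and consider the columns $x\in I$ with $2^i\le r_x<2^{i+1}$. By \eqref{eq:upper}, the block of $T$ formed by these columns and the rows with $r_y<2^{i+1}$ has expected norm at most $C2^{-i/2}$. For $j>i$, the block formed with the rows $2^j\le r_y<2^{j+1}$ has expected norm at most $C2^{-j/2}$. Summing over $j$, and then over $i$ with the help of \eqref{eq:ainv},
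$$
\bE\,\Theta(L)\le C\sum_{2^i\le L}2^{-i/2}\big(1+2^{3i/4}L^{-1/4}\big)\le C'.
$$

Write $T_{xy}=\sigma(x-y)\chi_{xy}$ with standard Gaussian variables $\chi_{xy}$. The integral $\mathcal I=\int_1^{e^\ell}\Theta(L)\,dL/L$ is a seminorm of $\chi$. Bounding the operator norm by the Hilbert--Schmidt norm and using the Cauchy--Schwarz inequality in $L$,
$$
\mathcal I^2\le\ell\sum_{|x|<|y|}\chi_{xy}^2\int_1^\infty\ind(x\in I,\ y\in O)\,\frac{\sigma(x-y)^2}{a_x(L)}\,\frac{dL}L.
$$
By \eqref{eq:upper} and \eqref{eq:ainv}, the integrand is at most $C/|x-y|$. It vanishes unless $|x|<L-L^{1/3}\le|y|$, which defines an interval of length at most $\frac32|x-y|$. Hence $\mathcal I$ is a Lipschitz function of $\chi$ with constant $C\sqrt\ell$. Gaussian concentration \cite{Led} gives $\bE e^{\theta\mathcal I}\le\exp(\theta\,\bE\mathcal I+C\theta^2\ell)$, and the lemma follows.
\end{proof}

\section{Lower bound on the self-energy}\label{sec:lower}

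In this section $d\ge1$ is arbitrary and \eqref{eq:lower} holds. We study
\begin{equation}\label{eq:Gamma}
\Gamma_x(z)=\Im\frac{-1}{R(z)_{xx}}=\eta\,\frac{\|R(z)e_x\|^2}{|R(z)_{xx}|^2}.
\end{equation}
By the Schur complement formula, $\Gamma_x(z)$ does not depend on $\xi_x$. Note also that $\Im R(z)_{xx}\le1/\Gamma_x(z)$. In a localized phase $\Gamma_x$ would be of order $\eta$.

\begin{theorem}[Polynomial gain for the self-energy]\label{th:self}
For all $\e,E_0>0$ there exist $c,\eta_0>0$ such that, for every cube $\Lambda$ of side $n$, $x\in\Lambda$, $|E|\le E_0$ and $1/n\le\eta\le\eta_0$,
$$
\bP\big(\Gamma_x(z)<\eta^{1-c}\big)\le\e.
$$
\end{theorem}

We translate $\Lambda$ so that $x=0$. By \eqref{eq:Gamma}, we have to show that the norm of $u=R(z)e_0$ is polynomially larger than $|u(0)|$. We do this by proving that $u$ gains mass at most scales.

\subsection{Reduction to one scale}

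For an integer $1\le L<n$, let $B=B_L=\Lambda\cap[-L,L]^d$ and $B^c=\Lambda\setminus B$. The cardinality $N=|B|$ satisfies $L^d\le N\le(3L)^d$. Define
$$
\Sigma=T_{B,B^c}(H_{B^c}-z)^{-1}T_{B^c,B},\qquad M=H_B-E-\Re\Sigma,\qquad \Xi=\eta+\Im\Sigma.
$$
The matrices $M$ and $\Xi$ are real symmetric and $\Xi\ge0$. The matrix $\Sigma$ is independent of $H_B$. By the Schur complement formula, the restriction of $u$ to $B$ satisfies
\begin{equation}\label{eq:schur}
(M-i\Xi)u_B=e_0,\qquad\text{and hence}\qquad\langle u_B,\Xi u_B\rangle=\Gamma_0(z)\,|u(0)|^2.
\end{equation}

\begin{lemma}[Influence of the exterior]\label{le:ext}
For $\eta\le1$ we have $\bE\tr\Xi\le CN$. For every $t>0$, the expected number of eigenvalues of $\Re\Sigma$ of modulus at least $t$ is at most $CN/t$.
\end{lemma}

\begin{proposition}[Growth across one scale]\label{pr:scale}
For all $\e,E_0>0$ there exist $\delta,\vartheta\in(0,1)$ and $N_0$ with the following property. Let $|E|\le E_0$, $\eta\le1$, $N\ge N_0$, and let $A\subset B$ be a deterministic set with $|A|\le\vartheta N$. With probability at least $1-\e$, every $w\in\bC^B$ satisfies
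$$
\dist(Mw,\bC e_0)\le\frac\delta N\|w\|\quad\Longrightarrow\quad\|\ind_{B\setminus A}w\|\ge\delta\|w\|.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:self}]
Take $\delta,\vartheta,N_0$ from Proposition \ref{pr:scale}, and an integer $\varrho\ge3/\vartheta$. Let $\mathcal K$ be the set of integers $k\ge1$ with $N_0\le\varrho^k\le\eta^{-1/(8d)}$. For small $\eta$ we have $|\mathcal K|\ge c'\log(1/\eta)$.

For $k\in\mathcal K$, take $B=B_{\varrho^k}$ and $A=B_{\varrho^{k-1}}$, so that $|A|\le\vartheta N$. We say that $k$ is good if the event of the proposition holds and $\tr\Xi\le\delta^2\eta^{-1/2}N^{-2}$. By Lemma \ref{le:ext}, the second condition fails with probability at most $CN^3\eta^{1/2}/\delta^2\le C'\eta^{1/8}/\delta^2$. For small $\eta$, each $k$ is thus good with probability at least $1-2\e$. By Markov's inequality, with probability at least $1-4\e$, at least half of the elements of $\mathcal K$ are good.

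Assume that this is the case and that $\Gamma_0(z)\le\eta^{1/2}$. For a good $k$, \eqref{eq:schur} gives $Mu_B=e_0+i\Xi u_B$ and
$$
\|\Xi u_B\|^2\le\tr\Xi\cdot\langle u_B,\Xi u_B\rangle\le\delta^2N^{-2}\|u_B\|^2.
$$
Hence $\|u_A\|^2\le(1-\delta^2)\|u_B\|^2$. For the other values of $k$, we use $\|u_A\|\le\|u_B\|$. Multiplying these inequalities,
$$
\frac{\Gamma_0(z)}\eta=\frac{\|u\|^2}{|u(0)|^2}\ge(1-\delta^2)^{-|\mathcal K|/2}\ge\eta^{-c}
$$
for some $0<c\le1/2$. The same bound is trivially true when $\Gamma_0(z)>\eta^{1/2}$. This proves the theorem, with $4\e$ in place of $\e$.
\end{proof}

\subsection{Proof of Lemma \ref{le:ext}}

Let $\bar\Sigma=T_{B,B^c}(T_{B^c}-z-i)^{-1}T_{B^c,B}$. Its trace norm is at most $\|T_{B,B^c}\|_\HS^2$, whose expectation is at most $CN$. By Lemma \ref{le:lloyd}, $\bE_\xi\Sigma=\bar\Sigma$, and the first claim follows.

Let $Z=\Sigma(\Sigma+it)^{-1}$. When the variables $(\xi_y)_{y\in B^c}$ range over the closed lower half-plane, we still have $\Im\Sigma\ge0$. So $Z$ is a bounded holomorphic function of these variables, and Lemma \ref{le:lloyd} gives $\bE_\xi Z=\bar\Sigma(\bar\Sigma+it)^{-1}$. In particular $|\bE\tr Z|\le CN/t$. For $f=(\Sigma+it)h$,
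$$
\Re\langle f,Zf\rangle=\|\Sigma h\|^2+t\langle h,\Im\Sigma\,h\rangle\ge\|Zf\|^2.
$$
Hence $\bE\|Z\|_\HS^2\le CN/t$. If $\|\Sigma h\|\ge t\|h\|$, then $\|Zf\|\ge\|f\|/2$. The number of singular values of $\Sigma$ that are at least $t$ is therefore at most $4\|Z\|_\HS^2$. By Weyl's inequalities, the corresponding number for $\Re\Sigma=(\Sigma+\Sigma^*)/2$ is at most twice as large.\qed

\subsection{Proof of Proposition \ref{pr:scale}}

We write $U=\OP(V)$ if for each $\e>0$ there exist $K$ and $N_0$, depending only on $\e,d,\sigma,E_0$, such that $\bP(|U|\le KV)\ge1-\e$ whenever $N\ge N_0$.

By \eqref{eq:lower}, $\sigma(x-y)\ge\sigma_-3^{-d}/N$ for $x,y\in B$. Let $\kappa=\sigma_-3^{-d}/2$. We may then write $T_B=T'+W$, where $T'$ and $W$ are independent centered Gaussian matrices and $W$ is a GOE matrix, with variance $\kappa^2/N^2$ off the diagonal and $2\kappa^2/N^2$ on it. Set
$$
D=M-W=\diag(\xi_x)_{x\in B}+J,\qquad J=T'-E-\Re\Sigma.
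$$
The three objects $(\xi_x)_{x\in B}$, $J$ and $W$ are independent. Let $\nu$ be an eigenvalue of $D$ of smallest modulus, and let $\varphi$ be an associated real unit eigenvector, both chosen as measurable functions of $D$.

\subsubsection*{Step one: there is a resonant state}
We claim that
\begin{equation}\label{eq:nu}
\nu=\OP(1/N).
\end{equation}
We have $\bE\|T'\|_\HS^2\le CN$. Together with Lemma \ref{le:ext} and Weyl's inequalities, this shows that for each $\e>0$ there exists $t$ such that, with probability at least $1-\e$, at least half of the eigenvalues of $J$ lie in $[-t,t]$. We condition on such a matrix $J$.

For $0<s\le N$, let $h(s)=N^{-1}\Im\tr(D-is/N)^{-1}$. By Lemmas \ref{le:lloyd} and \ref{le:var}, the conditional mean of $h(s)$ lies between $c_0=1/(2t^2+8)$ and $1$, and its conditional variance is at most $1/s$. Choose $s$ so large that $h(s)\ge c_0/2$ with probability at least $1-\e$. If $|\nu|\ge s'/N$, then every eigenvalue $\lambda$ of $D$ satisfies $\lambda^{-2}\le2/(\lambda^2+s'^2/N^2)$, and thus $h(s)\le(2s/s')\,h(s')$. By Markov's inequality, the probability that $h(s)\ge c_0/2$ and $|\nu|\ge s'/N$ is at most $4s/(c_0s')$. Taking $s'$ large proves \eqref{eq:nu}.

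\subsubsection*{Step two: the set $A$ is not resonant}
Let $G=(M-i/N)^{-1}$. By the Ward identity and Lemma \ref{le:lloyd},
$$
\bE\|G\ind_A\|_\HS^2=N\sum_{x\in A}\bE\Im G_{xx}\le N|A|\le\vartheta N^2.
$$
The same bound holds for $(D-i/N)^{-1}$. Since $\varphi=(\nu-i/N)(D-i/N)^{-1}\varphi$, we deduce from \eqref{eq:nu} that
\begin{equation}\label{eq:Asmall}
N^{-1}\|G\ind_A\|=\OP(\sqrt\vartheta),\qquad\|\ind_A\varphi\|=\OP(\sqrt\vartheta).
\end{equation}

\subsubsection*{Step three: the GOE excites the resonant state}
Let $\psi=Ge_0$ and $\psi_\varphi=\langle\varphi,\psi\rangle$. We claim that
\begin{equation}\label{eq:excite}
\|\psi\|=\OP(|\psi_\varphi|).
\end{equation}
Let $P$ be the orthogonal projection on $\varphi^\perp$, and let $Q=(PMP-i/N)^{-1}$, acting on $\varphi^\perp$. Since $\varphi$ is an eigenvector of $D$, we have $\tau:=PM\varphi=PW\varphi$. The law of $W$ is orthogonally invariant. Hence, conditionally on $D$ and $PWP$, the vector $\tau$ is centered Gaussian with covariance $\kappa^2N^{-2}P$.

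Lemma \ref{le:var} gives $\tr G=\OP(N)$. Moreover,
$$
|\tr G-\tr Q|=\frac{|\langle\varphi,G^2\varphi\rangle|}{|\langle\varphi,G\varphi\rangle|}\le N.
$$
So $\tr Q=\OP(N)$ and $\|Q\|_\HS^2=N\Im\tr Q=\OP(N^2)$. Computing conditional means and variances with respect to $\tau$, we get
\begin{equation}\label{eq:tau}
\tau^{\top}Q\tau=\OP(1/N),\qquad\|Q\tau\|=\OP(1).
\end{equation}
With $q=QPe_0$, the equation $(M-i/N)\psi=e_0$ reads
$$
P\psi=q-\psi_\varphi\,Q\tau,\qquad
\psi_\varphi\Big(\nu+\langle\varphi,W\varphi\rangle-\frac iN-\tau^{\top}Q\tau\Big)=\varphi(0)-\tau^{\top}q.
$$
The expression in parentheses is $\OP(1/N)$, by \eqref{eq:nu} and \eqref{eq:tau}. The vector $q$ is a function of $D$ and $PWP$. Conditionally on these, either the real or the imaginary part of $\tau^\top q$ is Gaussian with standard deviation at least $\kappa\|q\|/(\sqrt2N)$. A Gaussian variable has a density bounded by the inverse of its standard deviation. Therefore
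$$
\|q\|/N=\OP\big(|\varphi(0)-\tau^\top q|\big)=\OP\big(|\psi_\varphi|/N\big).
$$
Together with the formula for $P\psi$ and \eqref{eq:tau}, this proves \eqref{eq:excite}.

\subsubsection*{Step four: conclusion}
Given $\e$, there exist $K$ and $N_0$, independent of $\vartheta$, such that for $N\ge N_0$ the bounds \eqref{eq:Asmall} and \eqref{eq:excite} hold with the constant $K$ on an event of probability at least $1-\e$. We work on this event.

Suppose that $\|w\|=1$, that $Mw=\beta e_0+r$ with $\beta\in\bC$ and $\|r\|\le\delta/N$, and that $\|\ind_{B\setminus A}w\|<\delta$. Then
$$
\beta\psi=G(Mw-r)=w+\frac iN\,Gw-Gr.
$$
Since $\|G\|\le N$, it follows that $\|\beta\psi-w\|\le K\sqrt\vartheta+2\delta$. We also have $|\langle\varphi,w\rangle|\le K\sqrt\vartheta+\delta$. Hence
$$
1-K\sqrt\vartheta-2\delta\le\|\beta\psi\|\le K|\beta\psi_\varphi|\le K\big(2K\sqrt\vartheta+3\delta\big).
$$
This is impossible if $\vartheta$ and $\delta$ are small enough in terms of $K$.\qed

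\section{Eigenvectors and spectral measures}\label{sec:proofs}

In this section $\Lambda$ is either $\{1,\dots,n\}^d$ or $\bZ^d$, and $\mu_x$ is the spectral measure of $H_\Lambda$ at $e_x$. By Lemma \ref{le:sa} and Fatou's lemma, Theorems \ref{th:frac} and \ref{th:self} remain true for $\Lambda=\bZ^d$, with the condition $\eta\ge1/n$ removed. We use repeatedly the inequality
\begin{equation}\label{eq:window}
\mu_x([\lambda-\eta,\lambda+\eta])\le2\eta\,\Im R(\lambda+i\eta)_{xx}.
\end{equation}
In finite volume, Lemma \ref{le:lloyd} shows that $\bE\mu_x$ is the convolution of the Cauchy law with a probability measure of second moment at most $\sum_y\sigma(y)^2$. Hence, for $E_0\ge1$,
\begin{equation}\label{eq:tail}
\bE\mu_x\big([-E_0,E_0]^c\big)\le C/E_0.
\end{equation}

\subsection{Proof of Theorem \ref{th:noloc}}

Fix $\e,E_0>0$, and take $c$ and $\eta$ as in Theorem \ref{th:self}. The random set
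$$
\mathcal S_\eta=\{\lambda\in[-E_0,E_0]:\Gamma_x(\lambda+i\eta)<\eta^{1-c}\}
$$
does not depend on $\xi_x$, and its expected Lebesgue measure is at most $2E_0\e$. By the spectral averaging bound of Lemma \ref{le:lloyd}, $\bE\mu_x(\mathcal S_\eta)\le E_0\e$. For $\lambda\in[-E_0,E_0]\setminus\mathcal S_\eta$, the right side of \eqref{eq:window} is at most $2\eta/\Gamma_x\le2\eta^c$. Therefore
\begin{equation}\label{eq:spread}
\bE\mu_x\Big(\big\{|\lambda|\le E_0:\ \mu_x([\lambda-\eta,\lambda+\eta])>2\eta^c\big\}\Big)\le E_0\e.
\end{equation}

In finite volume we take $\eta=1/n$. If $v_k$ has eigenvalue $\lambda_k$, then $v_k(x)^2\le\mu_x(\{\lambda_k\})$. Averaging \eqref{eq:tail} and \eqref{eq:spread} over $x$, we get for large $n$
$$
1-m_n(2n^{-c})\le C/E_0+E_0\e.
$$
Choosing first $E_0$ large and then $\e$ small gives the statement of Theorem \ref{th:vect}(ii).

In infinite volume, a point $\lambda\in[-E_0,E_0]$ at which the upper limit in \eqref{eq:locdim} vanishes belongs to the set in \eqref{eq:spread} for all small $\eta$. By Fatou's lemma, the expected $\mu_x$-measure of these points is at most $E_0\e$. Since $\e$ and $E_0$ are arbitrary, the lower bound in \eqref{eq:locdim} holds. In particular no $\mu_x$ has an atom, and $H$ has no eigenvalue.\qed

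\subsection{Proof of Theorem \ref{th:spec}}

Let $c\in(0,1)$ be an exponent for which Theorem \ref{th:frac} holds, and let $E_0\ge1$. Consider the intervals $\mathcal J=[j\eta,(j+1)\eta)$, $j\in\bZ$, that meet $[-E_0,E_0]$. We call $\mathcal J$ light if $\mu_x(\mathcal J)\le\eta^{1-c}$, and heavy otherwise. By \eqref{eq:window} and Theorem \ref{th:frac}, $\bE\mu_x(\mathcal J)^{1/4}\le C\eta^{1/4+c}$. Hence
\begin{equation}\label{eq:light}
\bE\sum_{\mathcal J\text{ light}}\mu_x(\mathcal J)\le\eta^{\frac34(1-c)}\sum_{\mathcal J}\bE\mu_x(\mathcal J)^{1/4}\le CE_0\,\eta^{c/4}.
\end{equation}
For $\Lambda=\bZ$, we apply the Borel--Cantelli lemma to the measure $\bP(d\xi,dT)\,\mu_x(d\lambda)$ along $\eta=2^{-k}$. Almost surely, $\mu_x$-almost every $\lambda\in[-E_0,E_0]$ lies in a heavy interval for all large $k$. This gives the upper bound in \eqref{eq:locdim}. The lower bound is part of Theorem \ref{th:noloc}.

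There are at most $\eta^{-1+c}$ heavy intervals of length $\eta$. So $\mu_x$ is carried by a set of Hausdorff dimension at most $1-c$, and in particular it is singular.\qed

\subsection{Proof of Theorem \ref{th:vect}}

Part (ii) has been proved. For (i), we use the same intervals with $\eta=1/n$. Let $N_{\mathcal J}$ be the number of eigenvalues of $H_n$ in $\mathcal J$. It is at most $2\eta\Im\tr R$, evaluated above the center of $\mathcal J$. Lemma \ref{le:var} then gives $\bE N_{\mathcal J}^2\le8$.

Fix $x$. There are at most $n^{1-c}$ heavy intervals. By the Cauchy--Schwarz inequality,
$$
\bE\sum_{\mathcal J\text{ heavy}}N_{\mathcal J}\le n^{(1-c)/2}\Big(\sum_{\mathcal J}\bE N_{\mathcal J}^2\Big)^{1/2}\le CE_0^{1/2}n^{1-c/2}.
$$
We split the sum $\sum_kv_k(x)^2\ind(v_k(x)^2\le t)$ according to whether $\lambda_k$ lies in a heavy interval, in a light interval, or in neither. Using \eqref{eq:light} and \eqref{eq:tail}, and averaging over $x$,
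$$
m_n(t)\le C\big(t\,E_0^{1/2}n^{1-c/2}+E_0\,n^{-c/4}+E_0^{-1}\big).
$$
The choice $t=n^{-1+c/8}$ and $E_0=n^{c/8}$ proves (i), with the exponent $c/8$.

It remains to check \eqref{eq:entropy}. The lower bound follows from (ii) with $\e=1/2$. For the upper bound, let $c$ now be the exponent in (i). Let $v$ be a unit vector, and let $m$ be the mass of its coordinates with $v(x)^2\le n^{-1+c}$. By concavity, these coordinates contribute at most $m\log(n/m)\le m\log n+1$ to $S(v)$. The other coordinates contribute at most $(1-c)\log n$. By (i), the mean entropy is at most $(1-c)\log n+O(1)$.\qed

\appendix

\section{Cauchy distributions}\label{app:cauchy}

Let $\Lambda$ be a finite set, $J$ a deterministic real symmetric matrix indexed by $\Lambda$, and $\Im z=\eta>0$. For $w$ in the product $\mathbb D$ of $|\Lambda|$ closed lower half-planes, set $G(w)=(J+\diag(w)-z)^{-1}$. For $a\in[0,1]^\Lambda$, set
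$$
w^a_x=(1-a_x)\xi_x-ia_x,\qquad G^a=G(w^a).
$$
The first lemma is classical. It goes back to Lloyd \cite{Llo}, and its last assertion is a case of the spectral averaging of Simon and Wolff \cite{SW}.

\begin{lemma}[Averaging holomorphic functions]\label{le:lloyd}
Let $F$ be bounded and continuous on $\mathbb D$, and holomorphic in its interior. Then $\bE F(w^a)=F(-i,\dots,-i)$. In particular $\bE G^a=(J-z-i)^{-1}$, which has norm at most $1$. Moreover, for $H_\Lambda$ with $\Lambda$ finite or $\Lambda=\bZ^d$, the average of $\mu_x$ over $\xi_x$ alone has a density bounded by $1/\pi$.
\end{lemma}

\begin{proof}
The Cauchy density is the Poisson kernel of the half-plane. The first assertion is Poisson's formula, applied to each variable in turn. For the last one, write $R(z)_{xx}=(\xi_x-f(z))^{-1}$, where $f$ does not depend on $\xi_x$ and $\Im f>0$. The average over $\xi_x$ is $(-i-f(z))^{-1}$, which has modulus at most $1$.
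\end{proof}

\begin{lemma}[Trading absorption for disorder]\label{le:deriv}
Let $\Phi$ be a real $C^2$ function on an open set of matrices containing $G(\mathbb D)$. Assume that $w\mapsto\Phi(G(w))$ and its derivatives of order at most two are bounded on $\mathbb D$. Then $a\mapsto\bE\Phi(G^a)$ is $C^1$ on $[0,1]^\Lambda$. Writing $G=G^a$ and $\Delta_t=Ge_xe_x^\top G/(t-G_{xx})$, we have
$$
\frac\partial{\partial a_x}\bE\Phi(G^a)=-\frac1\pi\,\bE\int_\bR\Big(\Phi(G+\Delta_t)-\Phi(G)-D\Phi(G)[\Delta_t]\Big)\,dt.
$$
\end{lemma}

\begin{proof}
The variable $(1-a_x)\xi_x$ has the law of the Cauchy process at time $1-a_x$. On functions with two bounded derivatives, the generator of this process is
$$
\mathcal Ah(s)=\mathrm{p.v.}\int_\bR\big(h(s+v)-h(s)\big)\frac{dv}{\pi v^2}.
$$
It follows that the partial derivatives of $\bE\Phi(G^a)$ exist and are continuous. With $\mathcal A$ acting on $\Re w_x$,
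$$
\frac\partial{\partial a_x}\bE\Phi(G^a)=\bE\Big(-\mathcal A(\Phi\circ G)+D\Phi(G)\big[iGe_xe_x^\top G\big]\Big).
$$
Adding $v$ to $w_x$ changes $G$ into $G-vGe_xe_x^\top G/(1+vG_{xx})$. This is $G+\Delta_t$ with $t=-1/v$, and $dv/v^2=dt$. Finally, since $\Im G_{xx}>0$, we have $\mathrm{p.v.}\int_\bR\Delta_t\,dt/\pi=iGe_xe_x^\top G$.
\end{proof}

\begin{lemma}[Variance of the trace]\label{le:var}
Let $f=\tr(J+\diag(\xi)-z)^{-1}$. Then $|\bE f|\le|\Lambda|$ and $\bE|f-\bE f|^2\le|\Lambda|/\eta$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{le:lloyd}. For the second, apply Lemma \ref{le:deriv} to $\Phi(G)=|\tr G|^2$ along the constant profiles $a_x=a$. The integrand equals $|(G^2)_{xx}|^2/|t-G_{xx}|^2$. By the Ward identity, $|(G^2)_{xx}|\le\Im G_{xx}/(\eta+a)$. Hence
$$
-\frac d{da}\bE|\tr G^a|^2=\bE\sum_x\frac{|(G^2)_{xx}|^2}{\Im G_{xx}}\le\frac{\bE\Im\tr G^a}{(\eta+a)^2}\le\frac{|\Lambda|}{(\eta+a)^2}.
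$$
We integrate over $a\in[0,1]$. At $a=0$ the trace is $f$, and at $a=1$ it is $\bE f$.
\end{proof}

\section{Self-adjointness}\label{app:sa}

\begin{lemma}[Infinite volume limit]\label{le:sa}
Almost surely, $H$ is essentially self-adjoint on the finitely supported vectors. Moreover, $(H_\Lambda-z)^{-1}_{xx}$ converges to $(H-z)^{-1}_{xx}$ as the cube $\Lambda$ increases to $\bZ^d$.
\end{lemma}

\begin{proof}
Since $\sigma$ is square summable, almost surely $He_x\in\ell^2(\bZ^d)$ for all $x$. For $z=\pm i$, let $\Pi$ be the projection on the orthogonal complement of the range of $H-z$. For a cube $\Lambda$, the identity $\Pi(H-z)\ind_\Lambda=0$ gives
$$
\Pi\ind_\Lambda=-\Pi\ind_{\Lambda^c}T\ind_\Lambda(H_\Lambda-z)^{-1}.
$$
By stationarity,
$$
|\Lambda|\,\bE\langle e_0,\Pi e_0\rangle=\bE\|\Pi\ind_\Lambda\|_\HS^2\le\sum_{x\in\Lambda,\,y\notin\Lambda}\sigma(x-y)^2=o(|\Lambda|).
$$
Thus $\Pi=0$ almost surely, which proves the first claim. The operators $\ind_\Lambda H\ind_\Lambda$ converge to $H$ on a core, hence in the strong resolvent sense.
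\end{proof}

\end{document}
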